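\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SLE}{\mathrm{SLE}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Convergence of spin interfaces to $\SLE_3$ for $s$-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

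\begin{document}
\maketitle

\begin{abstract}
An $s$-embedding is a tiling by tangential quads whose geometry encodes the coupling constants of a planar Ising model. We prove that the spin interface of this model converges to $\SLE_3$ as soon as the mesh tends to zero and the lifted tilings converge uniformly to a space-like plane, or more generally to a maximal surface, in Minkowski space. Nothing is assumed about angles, ratios of side lengths, degrees or coupling constants. The result covers all critical doubly periodic graphs, all isoradial graphs and circle patterns, and Delaunay triangulations of arbitrary point sets. On the way, we find the asymptotics of boundary spin correlations in rough domains. The proof uses no crossing estimate. It rests on a maximum principle and on barriers obtained from a linear problem in an equilateral triangle.
\end{abstract}

\section{Introduction}

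Schramm \cite{Schramm} introduced the $\SLE$ curves as candidates for the scaling limits of interfaces in critical planar models. The Ising model has two such interfaces: the wall between its $+$ and $-$ spins, and the interface of its random-cluster (FK) representation. On the square lattice, and on isoradial graphs with angles bounded away from zero, they converge respectively to $\SLE_3$ and to $\SLE_{16/3}$ \cite{Smirnov,CS,CDHKS}. Universality predicts the same limits on far more general weighted graphs, provided that these are drawn in the right way.

The drawings proposed by Chelkak \cite{ChelkakICM,Chelkak} for this purpose are the \emph{$s$-embeddings}. They are tilings by tangential quads, with vertices colored black and white, in which the shape of each tile determines a coupling constant. Melotti, Ramassamy and Th\'evenin \cite{MRT} showed that the star-triangle transformation acts on them by a local cube move, as it does on rhombus tilings. Here we address the question for which these tilings were designed, that of the scaling limit.

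Since the tiles are tangential, there is a function $Q$ on the vertices such that
\begin{equation}\label{eq:Q}
Q(v)-Q(u)=|v-u|
\end{equation}
whenever a black vertex $v$ is adjacent to a white vertex $u$. It lifts the tiling to the Minkowski space $\R^{2,1}$. In the limit, the mean curvature of the lift plays the role of a mass \cite[Section 2.7]{Chelkak}. Conformal invariance is therefore expected when the limit is a \emph{maximal surface}, that is, a space-like surface with zero mean curvature. The basic case is $Q\to0$. Our main result says that this macroscopic condition suffices by itself (see Theorem~\ref{thm:sle} for the precise statement).

\begin{theorem}\label{thm:main}
Consider $s$-embeddings whose mesh tends to zero and whose lifts converge uniformly to a maximal surface. In any converging sequence of simply connected domains with Dobrushin boundary conditions, the leftmost and the rightmost spin interfaces converge in law to the same chordal $\SLE_3$, for the conformal structure of the surface.
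\end{theorem}

\begin{corollary}\label{cor:examples}
The spin interface converges to $\SLE_3$, as the mesh tends to zero, for the following models:
\begin{enumerate}[label=(\roman*)]
\item every critical ferromagnetic Ising model on a doubly periodic planar graph, after a linear change of coordinates;
\item the critical model on isoradial graphs and Lis's model on circle patterns \cite{Lis}, with no bound on angles or on ratios of radii;
\item the model on the Delaunay triangulation of an arbitrary locally finite set, with
\[
\sinh 2J=\frac{\cos\frac{\alpha+\beta}{2}}{\sqrt{\sin\alpha\sin\beta}}
\]
on an edge whose two opposite angles are $\alpha$ and $\beta$. The mesh is here the supremum of the circumradii.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} is deduced from a statement on correlations, which holds with no regularity of the boundary (see Theorem~\ref{thm:corr}).

\begin{theorem}\label{thm:corrintro}
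In the same setting, let $\phi$ map the limiting domain conformally onto the unit disk. With free boundary conditions, the correlation of two boundary spins satisfies
\[
\langle\sigma_a\sigma_c\rangle\sim\frac{\pi N_aN_c}{|\phi(a)-\phi(c)|},
\]
where the factor $N_a$ does not depend on $c$, nor $N_c$ on $a$. In particular, cross-ratios of boundary correlations have conformally invariant limits.
\end{theorem}

Let us compare with earlier work. For the FK interface, convergence was proved by Chelkak \cite{Chelkak} when $Q$ is of the order of the mesh and by Park \cite{Park} near maximal surfaces. Both assume bounded geometry: all side lengths are comparable and all angles are bounded below. Under this assumption, Chelkak and Wei \cite{CW} proved crossing estimates in rough domains, and pointed out that these allow one to pass from Park's theorem to loop ensembles. Mahfouf obtained crossing estimates under a weaker fatness condition on the tiles \cite{MahfoufRSW}, and treated bulk spin correlations on doubly periodic graphs \cite{MahfoufSpin}. For the spin interface beyond isoradial graphs, we know of results for the $3$-$12$ lattice \cite{MouWu} and for weak random perturbations of the square lattice \cite{OpenAI}. We are not aware of a previous proof of any of the three items of Corollary~\ref{cor:examples}.

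The regularity theory on $s$-embeddings \cite{Chelkak,CLR} needs a fatness condition to bound the fermionic observables. We never estimate these observables pointwise. We work only with the primitives of their squares, introduced by Smirnov \cite{Smirnov}. The difference of two such primitives obeys a maximum principle, which appears in \cite{Chelkak} and is credited there to Park. Our first new ingredient is a construction, on any tiling, of enough test functions to turn this principle into harmonicity, in the manner of viscosity solutions \cite{BS}. Its use of an equilateral triangle recalls Smirnov's proof of Cardy's formula \cite{SmirnovPerco}. The second one is an argument on sign changes that determines the boundary correlations. Ratios of these correlations then serve as martingales, as in the work of Hongler and Kyt\"ol\"a \cite{HK}.

\subsection*{Organization of the paper}

Section~\ref{sec:def} contains the definitions, and Section~\ref{sec:max} the discrete maximum principles. In Section~\ref{sec:barriers} we construct the barriers and pass to the limit in the bulk. We prove Theorem~\ref{thm:corrintro} in Section~\ref{sec:boundary}, then Theorem~\ref{thm:main} and Corollary~\ref{cor:examples} in Section~\ref{sec:sle}. Appendix~\ref{sec:app} lists the facts that we use on conformal maps and Loewner chains.

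\section{Definitions}\label{sec:def}

In this section we introduce the tilings, the interfaces and the observables. We identify $\C$ with $\R^2$ and write $w\cdot w'$ for the scalar product.

\subsection{$s$-embeddings and maximal surfaces}

An \emph{$s$-embedding} is a locally finite side-to-side tiling of a simply connected region by simple, possibly non-convex, quads $ABCD$ with $AB+CD=BC+DA$. Its vertices are alternately black and white. We draw the two diagonals of each tile as polygonal arcs inside it which cross once. The black diagonals are the \emph{edges} of a plane graph $G$, whose faces correspond to the white vertices.

The function $Q$ of \eqref{eq:Q} is $1$-Lipschitz on the four vertices of a tile, and we extend it to a $1$-Lipschitz function on the tile. The extension has to be affine on the sides, so $Q$ is continuous and locally $1$-Lipschitz.

Let $U$ be a simply connected domain and let $\vartheta:U\to\R$ be smooth, with $|\nabla\vartheta|<1$. The graph of $\vartheta$ is maximal if and only if $\Re z$, $\Im z$ and $\vartheta$ are harmonic for the Riemannian metric $|dz|^2-d\vartheta^2$.

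\begin{definition}\label{def:approx}
A sequence of $s$-embeddings indexed by $\delta\to0$ \emph{approximates} $\vartheta$ if the tiles cover $U$, have diameter at most $\delta$, and $|Q^\delta-\vartheta|\le\delta$ on $U$.
\end{definition}

We fix such a sequence, with $\vartheta$ maximal, and often omit the index $\delta$. The words harmonic and conformal refer to the above metric. From Section~\ref{sec:screens} on, we work in a global isothermal chart of $U$, where they have their usual meaning. This chart is bi-Lipschitz on compact sets.

\subsection{Spinors and the propagation equation}

For a side $s=(v,u)$, with $v$ black and $u$ white, let $\xi(s)$ be a square root of $v-u$. A \emph{spinor} assigns to $s$ a real number $X(s)$ whose sign changes with the choice of this root. To compare two sides of a tile which meet at a vertex, we \emph{transport} the root continuously across the tile, so that $\xi$ turns by half of the angle. Transport around a vertex, or around a tile, turns $\xi$ monotonically by exactly $\pi$.

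Let $X_1,\dots,X_4$ be the successively transported values on the sides $(v,u)$, $(v,u')$, $(v',u')$, $(v',u)$ of the tile of an edge $e=vv'$. There is a unique $\theta=\theta_e\in(0,\frac\pi2)$ for which $\xi$ satisfies the \emph{propagation equation}
\begin{equation}\label{eq:prop}
X_2=X_1\cos\theta+X_3\sin\theta,\qquad X_4=-X_1\sin\theta+X_3\cos\theta,
\end{equation}
see \cite{ChelkakICM} and \cite[Section 3.2]{MRT}. In terms of the half-angles of the tile,
\begin{equation}\label{eq:theta}
\tan^2\theta=\frac{\sin\phi_v\sin\phi_{v'}}{\sin\phi_u\sin\phi_{u'}}.
\end{equation}
A \emph{solution} is a spinor satisfying \eqref{eq:prop}. On one tile, the solutions are the spinors $F\cdot\xi$ with $F\in\R^2$. For two solutions $X,Y$, the rule
\[
H_{X,Y}(v)-H_{X,Y}(u)=X(s)Y(s),\qquad s=(v,u),
\]
is consistent around each tile and defines $H_{X,Y}$ up to a constant. We write $H_X=H_{X,X}$.

\subsection{Discrete domains and interfaces}\label{sec:domains}

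A \emph{discrete domain} is a finite connected subgraph $\Omega$ of $G$ whose bounded faces are faces of $G$. Its union with these faces is denoted by $|\Omega|$. The edges of $G$ outside $\Omega$ are \emph{absent}, and the white vertices outside $|\Omega|$ are \emph{outer}. A side $s=(v_s,u)$ is \emph{outer} if $v_s\in\Omega$ and $u$ is outer.

The outer sides are cyclically ordered around $\Omega$. Two consecutive ones belong to a common tile. They share a white vertex if the edge of this tile is in $\Omega$, and a black vertex otherwise. Transport along this cycle changes the sign of $\xi$, because the total number of vertices, edges and bounded faces of $\Omega$ is odd.

\begin{definition}\label{def:admissible}
Let $D^\delta$ be simply connected domains, contained in a fixed compact subset of $U$, which converge in the Carath\'eodory sense to a domain $D$ with base point $o$. The sequence $(\Omega^\delta,D^\delta)$ is \emph{admissible} if $o\in|\Omega^\delta|\subset D^\delta$ and every outer side $s$ has a \emph{leg}: a simple arc from $v_s$ to $\partial D^\delta$ which starts along $s$, meets $|\Omega^\delta|$ only at $v_s$, and has diameter $o(1)$ uniformly in $s$.
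\end{definition}

For instance, $D^\delta$ may be a thin neighborhood of $|\Omega^\delta|$. Every compact subset of $D$ is eventually contained in $|\Omega^\delta|$. Let $\phi^\delta:D^\delta\to\D$ be the Riemann map normalized at $o$. We say that outer sides $a=a^\delta$ \emph{tend to} $\hat a\in\partial\D$ if $\phi^\delta(v_a)\to\hat a$.

Put $x_e=\tan(\theta_e/2)$. We place the spins on the white vertices of $|\Omega|$, and give the weight $x_e$ to each edge $e\in\Omega$ which separates opposite spins. Such an edge is a \emph{wall}. The choice of color is immaterial, as exchanging the colors replaces $\theta_e$ by $\frac\pi2-\theta_e$ and $\vartheta$ by $-\vartheta$.

Given two outer sides $a,b$, the \emph{Dobrushin boundary conditions} put $+$ along one boundary arc between them and $-$ along the other. The walls then form a set $\omega$ of edges whose vertices of odd degree are $v_a$ and $v_b$, with weight $\prod_{e\in\omega}x_e$. Let $Z_\Omega(v_a,v_b)$ be the sum of these weights, and $Z_\Omega$ the analogous sum over even subgraphs. By the high-temperature expansion,
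\begin{equation}\label{eq:HT}
Z_\Omega(v_a,v_b)/Z_\Omega=\langle\sigma_a\sigma_b\rangle_\Omega
\end{equation}
is the correlation of $v_a$ and $v_b$ in the Ising model on the black graph $\Omega$, with free boundary conditions and $\tanh J_e=x_e$. Brackets always refer to this model.

Regard the legs of $a$ and $b$ as two more walls. Around a black vertex, the walls delimit sectors which are alternately $+$ and $-$. Join the two walls of each $+$ sector by a very small circular arc inside this sector. This produces loops and one simple curve $\gamma_+$ in $D^\delta$ between two boundary points. Using the $-$ sectors gives $\gamma_-$. These are the two extreme \emph{interfaces}: every path of walls from $a$ to $b$ runs between them.

\subsection{The observables}

\begin{definition}
A spinor $X$, defined on the sides with black vertex in $\Omega$, is \emph{regular} at a vertex $p\in|\Omega|$ if the following holds for each tile at $p$: if its edge is in $\Omega$, then $X$ is a solution on it; if its edge is absent, then $X$ has the same transported value on its two sides at $p$.
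\end{definition}

Let $a$ be an outer side. The Kadanoff--Ceva observable $X_a(s)$, for $s=(v,u)$, is up to sign the correlation of $\sigma_{v_a}\sigma_v$ with a disorder line from $u$ to the outer face. We use its standard properties \cite{KC,CCK}, see also \cite[Section 2.1]{Chelkak}. The side $a$ is split into two copies, one for each adjacent tile, and we call $v_a$ a \emph{marked} vertex. The above relations hold on all tiles, so that $X_a$ is regular at every vertex except $v_a$. When transported along the boundary from one copy of $a$ to the other,
\begin{equation}\label{eq:Xbdry}
X_a(s)=\langle\sigma_a\sigma_s\rangle_\Omega>0 .
\end{equation}

For a linear combination $X$ of such observables, we define $H_X$ after giving each outer side its own copy of its white endpoint. On these copies $H_X$ is constant between consecutive marked sides, and we call these constants its \emph{boundary values}. We normalize $H_a=H_{X_a}$ to have boundary value $0$. Thus $H_a(v_s)=\langle\sigma_a\sigma_s\rangle^2$ for every outer side $s$, and $H_a(v_a)=1$.

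\section{Sign changes and maximum principles}\label{sec:max}

All the discrete inequalities of this paper come from one computation on a tile. We say that $X$ \emph{changes sign} at a vertex of a tile if its two transported values at this vertex have a non-positive product. Two observations will be used repeatedly.

\begin{enumerate}[label=(S\arabic*)]
\item If $X$ is regular at $p$ and is not identically zero around $p$, then in some tile it changes sign at $p$ with two values that are not both zero. Indeed a full turn reverses the sign. The edge of this tile cannot be absent.
\item If a solution changes sign both at a black vertex $v$ and at a white vertex $u$ of one tile, then it vanishes on $(v,u)$. Indeed, for $F\ne0$, the function $F\cdot\xi$ vanishes only once during a half-turn of $\xi$.
\end{enumerate}

\subsection{Comparison and monotone paths}

\begin{lemma}\label{lem:tile}
Let $X,Y$ be solutions on a tile with opposite vertices $p,p'$. Assume that $X$ changes sign at $p$, and that $|Y|\le|X|$ on the two sides at $p$, with at least one strict inequality. Then $H_X-H_Y$ increases strictly from $p$ to $p'$ if $p$ is black, and decreases strictly if $p$ is white.
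\end{lemma}

\begin{proof}
For $p=v$, equation \eqref{eq:prop} gives
\[
H_X(v')-H_X(v)=X_3^2-X_2^2=\frac{(X_1^2+X_2^2)\cos^2\theta-2X_1X_2\cos\theta}{\sin^2\theta}.
\]
As $-X_1X_2=|X_1X_2|\ge-Y_1Y_2$, this exceeds the same expression for $Y$. At a white vertex the formula holds with the opposite sign and with sine and cosine exchanged.
\end{proof}

The next statement is a form of the comparison principle of \cite{Chelkak} which includes the black vertices on the boundary.

\begin{proposition}\label{prop:max}
Let $X,Y$ be regular at all vertices of a set $W\subset|\Omega|$, and let $\partial W$ consist of the other vertices joined to $W$ by a side or by a diagonal that is not an absent edge. Then the extrema of $H_X-H_Y$ on $W\cup\partial W$ are attained on $\partial W$.
\end{proposition}

\begin{proof}
Multiplying $Y$ by a constant arbitrarily close to $1$, we may assume that $|X|=|Y|$ only where both vanish. Suppose that the maximum is attained at a black vertex $p\in W$. Then $|Y|\le|X|$ around $p$, and (S1) and Lemma~\ref{lem:tile} force $X=Y=0$ around $p$. The same holds at a white vertex, by exchanging $X$ and $Y$. The maximum thus spreads along sides until it reaches $\partial W$. The minimum is treated symmetrically.
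\end{proof}

A step along an edge of $\Omega$ is \emph{ascending} if $X$ changes sign, in the tile of this edge, at the starting vertex. A step along a white diagonal which crosses an edge of $\Omega$ is \emph{descending} under the same condition. By Lemma~\ref{lem:tile} with $Y=0$, the function $H_X$ increases along ascending steps and decreases along descending ones, strictly unless $X$ vanishes on the tile.

\begin{lemma}\label{lem:paths}
Let $X$ be a linear combination of observables. From each vertex of $\Omega$ there is an ascending path to a marked vertex. From each white vertex of $|\Omega|$ there is a descending path to an outer vertex. In particular $0\le H_a\le1$.
\end{lemma}

\begin{proof}
Suppose that no marked vertex can be reached, and take a reachable vertex which maximizes $H_X$. By (S1), $X$ vanishes around it. All its neighbors in $\Omega$ are then reachable maximizers as well, which contradicts the connectedness of $\Omega$. Descending paths are obtained in the same way.
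\end{proof}

\subsection{Subsolutions}

\begin{definition}\label{def:sub}
Let $\epsilon\in\{+,-\}$. A function $f$ on vertices is an \emph{$\epsilon$-subsolution} at $p$ if the following holds for every solution $Y$ on the tiles around $p$ whose absolute values at $p$ avoid some finite set: there is a side or a diagonal from $p$, called an \emph{escape}, along which $f-\epsilon H_Y$ increases strictly.

A path $\Gamma$ of diagonals is a \emph{screen} for a subsolution $f\ge0$ if $f$ vanishes on $\Gamma$ and if, wherever $f>0$, the escapes can be chosen not to cross $\Gamma$.
\end{definition}

If $f\ge f'$ with equality at $p$, then an escape from $p$ for $f'$ is also one for $f$.

\begin{lemma}\label{lem:examples}
\begin{enumerate}[label=(\roman*)]
\item If $X$ is regular at $p$, then $H_X$ is a $+$-subsolution at $p$, with escapes that are not absent edges. If moreover $p$ has no outer side, then $-H_X$ is a $-$-subsolution at $p$.
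\item A non-negative function is a subsolution of both signs at each of its zeros.
\item An ascending path from $v$ is a screen for $(H_X(v)-H_X)_+$, at vertices where $X$ is regular and which have no outer side.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $|Y|\ne|X|$ on the sides at $p$. If none of these sides is an escape, then one of the two spinors is strictly larger in absolute value on all of them. It is $X$ when $p$ is black and $\epsilon=+$, or when $p$ is white and $\epsilon=-$, and it is $Y$ otherwise. By Lemma~\ref{lem:tile}, a tile where this spinor changes sign at $p$ provides a diagonal escape. This proves (i). The same argument with $X=0$ shows that constants are subsolutions, which gives (ii).

In (iii), only a white diagonal could cross the path. It is used only in a tile where $X$ changes sign at $p$ with two non-zero values. By (S2), such a tile carries no ascending step.
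\end{proof}

\section{Barriers and subharmonic limits}\label{sec:barriers}

For uniformly bounded functions $f^\delta$ on the vertices, let
\[
f^*(x)=\limsup_{\delta\to0,\ p\to x}f^\delta(p).
\]
This function is upper semicontinuous. The main result of this section is the only place where the geometry of the tilings is used.

\begin{theorem}\label{thm:subharmonic}
If the $f^\delta$ are $\epsilon$-subsolutions at all vertices of an open set, then $f^*$ is subharmonic there.
\end{theorem}

\subsection{A linear problem in a triangle}

The symmetric matrix
\[
M=\frac12\begin{pmatrix}Q+\Re z&\Im z\\ \Im z&Q-\Re z\end{pmatrix}
\]
has increments $M(v)-M(u)=\xi\xi^{\mathsf T}$. On a tile where $X=F\cdot\xi$ and $Y=F'\cdot\xi$, we therefore have $H_{X,Y}=F^{\mathsf T}MF'+\mathrm{const}$. This formula extends $H_{X,Y}$ continuously to the union of the tiles, with local Lipschitz constant $O(\sup|F|\sup|F'|)$.

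We may replace $\xi$ by $A\xi$ and $M$ by $AMA^{\mathsf T}$ for a fixed $A\in\mathrm{SL}_2(\R)$, without moving the tiles. This changes neither the solutions, nor the functions $H$, nor the sense and number of half-turns made by $\xi$. On $M$ it acts as a Lorentz transformation, since $-4\det dM=|dz|^2-dQ^2$. When $\vartheta$ is linear we can thus choose $A$, and an additive constant, so that $M$ converges uniformly to the matrix $M_0(\zeta)$ given by
\begin{equation}\label{eq:M0}
\tau^{\mathsf T}M_0(\zeta)\tau=\tfrac12\big(|\tau|^2+\Re(\bar\tau^2\zeta)\big),\qquad\tau\in\C.
\end{equation}
Here $\zeta$ is an orientation-preserving real-linear coordinate with $|d\zeta|^2=|dz|^2-d\vartheta^2$.

\begin{proposition}\label{prop:barrier}
Suppose that the tilings approximate a linear function $\vartheta$ on $\{|\zeta|<3\}$, and normalize $\xi$ as above. For every $\alpha\in\C$ there are solutions $Y^\delta=F^\delta\cdot\xi$ near $\{|\zeta|\le\frac12\}$, with $F^\delta$ uniformly bounded, such that for all $\lambda\in\C$,
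\[
H_{Y^\delta,\lambda\cdot\xi}\longrightarrow\tfrac14\Re(\bar\alpha\bar\lambda\zeta^2)\qquad\text{uniformly on }\{|\zeta|\le\tfrac12\}.
\]
\end{proposition}

\begin{proof}
Take unit vectors $\tau_1$, $\tau_2=e^{i\pi/3}\tau_1$, $\tau_3=e^{2i\pi/3}\tau_1$, none of which is orthogonal to any $\xi(s)$. This excludes countably many $\tau_1$, so by linearity it is enough to treat $\alpha=i\tau_1^3$. Consider the equilateral triangles
\[
T'=\{\zeta:\Re(\bar\tau_j^2\zeta)\ge-1,\ j=1,2,3\},\qquad T=\{w:\alpha\bar w\in T'\}.
\]
The $j$-th side of $T$ is parallel to $\tau_j$. The sides $1,2,3$ are in counterclockwise order on $T'$ and in clockwise order on $T$.

\emph{Step 1: the linear system.} Choose simple cycles of sides which converge to $\partial T'$ as curves. Cut each cycle into three arcs, converging to the three sides of $T'$, at the midpoints of three of its sides. Say that the cycle has $2n$ sides and encloses $N$ tiles. It then encloses $2N-n$ sides.

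Walk counterclockwise along the cycle, carrying two line directions: the one orthogonal to $\xi(s)$ for the current side $s$, and that of $\tau_j$ for the current arc $j$. At each vertex, transport the first one through the enclosed tiles. It turns clockwise by less than $\pi$, and by $(n-1)\pi$ in total, since the angles of the cycle add up to $(2n-2)\pi$. At each of the three midpoints, turn the second one counterclockwise by $\pi/3$. The angle between the two directions varies monotonically by $n\pi$. Hence they coincide at exactly $n$ of the vertices and midpoints, which we call \emph{pinned}.

The unknowns are a vector $F\in\R^2$ for each tile and a number $t\in\R$. On each enclosed side we require the two values of $Y(s)=F\cdot\xi(s)$ to agree. Let
\[
L_s=\{w:w\cdot\xi(s)=Y(s)\},
\]
and let $\ell_j=\{w:\Re(\bar\tau_j^2\alpha\bar w)=-t\}$, the line which carries the $j$-th side of $tT$. At a pinned vertex of the arc $j$, between sides $s$ and $s'$ of the cycle, we require $L_s,L_{s'},\ell_j$ to be concurrent. At a pinned midpoint of $s$, between the arcs $j$ and $j+1$, we require $L_s,\ell_j,\ell_{j+1}$ to be concurrent. These are $2N$ homogeneous linear equations in $2N+1$ unknowns, so there is a non-zero solution.

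\emph{Step 2: $F$ is bounded.} To each vertex $p$ of the enclosed tiles, associate the cyclic list of the lines $L_s$, for the sides $s$ of these tiles at $p$, in counterclockwise order. If $p$ is an unpinned vertex of the arc $j$, insert $\ell_j$ between the two sides of the cycle. To an unpinned midpoint $p$, associate the list $(\ell_j,\ell_{j+1},L_s)$. By the definition of pinning, the directions in each list are distinct and make exactly one counterclockwise half-turn.

Let $\Pi_p$ be the closed polygon which follows these lines in order, and let $\nu_p$ be minus its winding number. Then $\nu_p\ge0$. Indeed, three such lines bound a clockwise triangle or are concurrent, and removing a line from a longer list changes the polygon by such a triangle.

The value of $F$ on a tile at $p$ is a vertex of $\Pi_p$. When all the polygons are added, the segments which come from a given side $s$ cancel. What remains is the clockwise boundary of $tT$. Therefore
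\begin{equation}\label{eq:cover}
\sum_p\nu_p=\mathbf 1_{tT}\quad\text{almost everywhere.}
\end{equation}
Each non-degenerate side of $\Pi_p$ borders the set $\{\nu_p>0\}$. So $\Pi_p$ is either a point or is contained in $tT$. If $t=0$, all the polygons are points. As the polygons of adjacent vertices meet, $F$ is then constant. Its value lies on the three lines $\ell_j$, so it is zero, a contradiction. We may thus take $t=1$. Some polygon is then not a point, and connectedness shows that all the values of $F$ lie in $T$.

\emph{Step 3: identification of the limit.} For a vertex $p$, consider the quadratic polynomial
\[
K_p(w)=\tfrac12H_{Y-w\cdot\xi}(p)=\tfrac12w^{\mathsf T}M(p)w-H_{Y,w\cdot\xi}(p)+\tfrac12H_Y(p).
\]
For a midpoint, use the polynomial of an endpoint of its side. Set $K=\sum_p\nu_pK_p$ on $T$. By \eqref{eq:cover}, near almost every point $K$ equals one of the $K_p$.

The polynomials at the two ends of a side $s$ differ by $\pm\frac12(Y(s)-w\cdot\xi(s))^2$, which vanishes on $L_s$ together with its gradient. Hence the singular parts of the first and second distributional derivatives of $K$ cancel inside $T$. So $K$ is of class $C^{1,1}$, with Hessian $\sum_p\nu_pM(p)$.

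By \eqref{eq:M0}, $\Delta K\to1$ uniformly. Along the $j$-th side of $T$, the second derivative of $K$ is $\tau_j^{\mathsf T}M(p)\tau_j$ with $p$ on or next to the arc $j$, and this tends to $0$ uniformly. Now the cubic
\[
K_0(w)=\tfrac14|w|^2+\tfrac1{12}\Re(\bar\alpha w^3)
\]
has Hessian $M_0(\alpha\bar w)$. In particular $\Delta K_0=1$, and $K_0$ is affine on the sides of $T$. Choose the additive constants in $H_{Y,w\cdot\xi}$ and $H_Y$, which amount to an affine function of $w$, so that $K=K_0$ at the vertices of $T$. Then $K\to K_0$ uniformly by the classical maximum principle, and in $W^{2,2}_{\mathrm{loc}}$ by the interior $L^2$ estimate for the Laplacian.

Consequently, for each interior point $w_0$ of $T$ there are points $w\to w_0$ and vertices $p$ such that the gradient and Hessian of $K_p$ at $w$ tend to those of $K_0$ at $w_0$. The convergence of the Hessians means that $\zeta(p)\to\zeta_0=\alpha\bar w_0$. That of the gradients then gives
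\[
H_{Y,\lambda\cdot\xi}(p)=\lambda\cdot\big(M(p)w-\nabla K_p(w)\big)\longrightarrow\lambda\cdot\tfrac14\alpha\bar w_0^2=\tfrac14\Re(\bar\alpha\bar\lambda\zeta_0^2).
\]
The functions $H_{Y,\lambda\cdot\xi}$ are uniformly Lipschitz by Step 2, so the convergence is uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subharmonic}]
If $f^*$ is not subharmonic, there are a smooth function $\psi$ with negative Laplacian and a point $x_0$ at which $f^*-\psi$ has a strict local maximum, equal to $0$.

We first reduce to the case $d\psi(x_0)\ne0$. For small $y$, let $m(y)$ be the maximum of $f^*-\psi(\cdot-y)$ on a small ball around $x_0$. It is attained at an interior point $x_y$. The function $m$ is Lipschitz, and $dm(y)=d\psi(x_y-y)$ wherever it is differentiable. If this always vanished, then $m=0$, so that $\psi(x_0-y)\ge\psi(x_0)$ for all small $y$. This is impossible when the Laplacian is negative. After translating $\psi$, adding a constant and moving $x_0$, we have $f^*\le\psi$ near $x_0$, with equality at $x_0$ and $d\psi(x_0)\ne0$.

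Normalize $\xi$ and $\zeta$ according to the tangent plane at $x_0$, with $\zeta(x_0)=0$. For $\lambda\in\C$, the function $\lambda^{\mathsf T}M\lambda$ is within $O(\delta)$ of an affine combination $h$ of $\Re z$, $\Im z$ and $\vartheta$. This $h$ is harmonic because the surface is maximal. Since $dh(x_0)=\frac12\Re(\bar\lambda^2d\zeta)$, we can choose $\lambda\ne0$ so that $\psi-\epsilon h$ has a critical point at $x_0$. Then, for some $\alpha\in\C$ and $\beta>0$,
\[
\psi-\epsilon h=\mathrm{const}+\tfrac\epsilon2\Re(\bar\alpha\bar\lambda\zeta^2)-\beta|\zeta|^2+o(|\zeta|^2).
\]

Let $r\to0$. Along a subsequence with $\delta=o(r^2)$ small enough, we have $f^\delta\le\psi+o(r^2)$ near $x_0$, and $f^\delta\ge\psi-o(r^2)$ at some vertex at distance $o(r)$ from $x_0$. The tilings rescaled by $1/r$ approximate the tangent plane. Let $F$ be given for them by Proposition~\ref{prop:barrier}, and put $Y=(\lambda+rF)\cdot\xi$ on the original tiling. On $\{|\zeta|\le r/2\}$,
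\[
H_Y=\lambda^{\mathsf T}M\lambda+2rH_{F\cdot\xi,\lambda\cdot\xi}+r^2H_{F\cdot\xi}=h+\tfrac12\Re(\bar\alpha\bar\lambda\zeta^2)+o(r^2).
\]
This remains true after a sufficiently small generic perturbation of $\lambda$, which makes $Y$ avoid the finite sets of Definition~\ref{def:sub}. The maximum of $f^\delta-\epsilon H_Y$ on this disk is then attained at a vertex with $|\zeta|=o(r)$. This vertex has no escape, a contradiction.
\end{proof}

\subsection{Screens}\label{sec:screens}

The following Beurling-type statement takes the place of crossing estimates.

\begin{lemma}\label{lem:screen}
Let $f^\delta\ge0$ be uniformly bounded $\epsilon$-subsolutions near a point $x$. Suppose that they have screens $\Gamma^\delta$ which pass within $o(1)$ of $x$ and have diameters bounded below. Then $f^*(x)=0$.
\end{lemma}

\begin{proof}
Take $x=0$ and a small $r>0$. Follow $\Gamma^\delta$ from near $0$ until it leaves $[-2r,2r]^2$. Splitting the sequence into four, we may assume that it leaves through the right side. This piece of $\Gamma^\delta$ separates the top of the rectangle $R=(\frac r2,\frac{3r}2)\times(-4r,4r)$ from its bottom.

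Let $f_1$ equal $f^\delta$ on the component of the top and $0$ elsewhere in $R$, and let $f_2=f^\delta-f_1$. By the screen property and Lemma~\ref{lem:examples}(ii), both are subsolutions on compact subsets of $R$. So $f_1^*$ and $f_2^*$ are subharmonic in $R$. They are bounded by $m=\sup_{B(0,5r)}f^*$, and they vanish respectively below height $-3r$ and above height $3r$.

It follows that $f^*=\max(f_1^*,f_2^*)\le(1-c)m$ on $B(r,r/4)$, for an absolute constant $c>0$. The mean value inequality on $B(0,2r)$ gives $f^*(0)\le(1-c/64)m$. As $r\to0$ we have $m\to f^*(0)$, hence $f^*(0)=0$.
\end{proof}

\section{Boundary correlations}\label{sec:boundary}

Fix an admissible sequence and vertices $o^\delta\to o$. For an outer side $a$, set $N_a=H_a(o^\delta)^{1/2}$. This section proves the following precise form of Theorem~\ref{thm:corrintro}.

\begin{theorem}\label{thm:corr}
If $a$ and $c$ tend to distinct points $\hat a,\hat c\in\partial\D$, then
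\[
\frac{\langle\sigma_a\sigma_c\rangle_{\Omega^\delta}}{N_aN_c}\longrightarrow\frac{\pi}{|\hat a-\hat c|}.
\]
\end{theorem}

We view $|\Omega^\delta|$ inside $\D$ by means of $\phi^\delta$. By \eqref{eq:beurling}, its edges, faces and legs become uniformly small there. Every point of $\partial\D$ is a limit of outer sides, as one sees by following a radius until it leaves $|\Omega^\delta|$. Outer sides with distinct limits have disjoint legs, so they are in the same cyclic order as their limits.

\subsection{Boundary values}

\begin{lemma}\label{lem:boundary}
Let $\eta\in\partial\D$. Let $f^\delta\ge0$ be uniformly bounded on the vertices of $|\Omega^\delta|$ near $\eta$, and zero on outer vertices. Suppose that, wherever it is positive near $\eta$, it is an $\epsilon$-subsolution with escapes that are not absent edges. Then $f^\delta(p^\delta)\to0$ whenever $\phi^\delta(p^\delta)\to\eta$.
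\end{lemma}

\begin{proof}
We may assume that $p^\delta$ converges to a point $x\in U$. By Koebe's theorem, $\dist(p^\delta,\partial D^\delta)\to0$. For small fixed $r$, the component of $p^\delta$ in $|\Omega^\delta|\cap B(x,r)$ has its image close to $\eta$, by \eqref{eq:beurling}. Keep $f^\delta$ on this component and replace it by $0$ at all other vertices of the tiling. An escape from a vertex of the component near $x$ ends in the component or at an outer vertex. The new function is therefore a subsolution near $x$.

The white endpoints of the outer sides form a closed path of diagonals which crosses only absent edges. It passes within $o(1)$ of $x$ and has diameter bounded below. This path is a screen, and Lemma~\ref{lem:screen} applies.
\end{proof}

\begin{lemma}\label{lem:limits}
Let $X$ be a linear combination of one or two observables, whose marked sides tend to distinct points. Suppose that the functions $H_X$ are uniformly bounded on compact subsets of $\overline\D$ minus these points.
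\begin{enumerate}[label=(\roman*)]
\item Along a subsequence, $H_X$ converges uniformly on these sets to a continuous function $h$. It is harmonic in $\D$, and on each open arc it equals the limit of the corresponding boundary value.
\item If $\eta$ lies on one of these arcs, then there is no neighborhood $V$ of $\eta$ such that $h<h(\eta)$ on $V\cap\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $p,p'$ be vertices tending to the same interior point. Let $v$ be $p$ if it is black, and a black neighbor of $p$ otherwise, so that $H_X(v)\ge H_X(p)$. An ascending path from $v$ to a marked vertex is a screen for $(H_X(v)-H_X)_+$. Lemma~\ref{lem:screen} gives $\limsup(H_X(p)-H_X(p'))\le0$. The functions $H_X$ are thus asymptotically equicontinuous in $\D$, and their limits are harmonic by Theorem~\ref{thm:subharmonic}.

Near a point $\eta$ of an arc, subtract the boundary value. Then $H_X\ge0$ at the black endpoints of outer sides. By Lemma~\ref{lem:examples}(i), both $(H_X)_+$ and $(-H_X)_+$ satisfy the assumptions of Lemma~\ref{lem:boundary}.

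(ii) Keep this normalization, and suppose that $h<0$ on $V\cap\D$. Take $y\in D$ whose image is very close to $\eta$, and a point $x\in\partial D$ nearest to $y$, at distance $r$. The component $W$ of $y$ in $|\Omega^\delta|\cap B(x,3r)$ has its image well inside $V$. Let $f=H_X$ on $W$, and $f=0$ at all other vertices.

We claim that $f$ is a $+$-subsolution in $B(x,2r)$. On $W$ this is Lemma~\ref{lem:examples}(i). A black vertex outside $W$ escapes along any side, and a white vertex of $|\Omega|\setminus W$ is surrounded by zeros. There remains an outer vertex $u$. Set $X=0$ on the sides whose black vertex is not in $W$. If no side at $u$ is an escape, then $|Y|>|X|$ around $u$. Take a tile in which $Y$ changes sign at $u$. If its edge is in $\Omega$, then $X$ is a solution on it, and the white diagonal is an escape by Lemma~\ref{lem:tile}. If its edge is absent, then $f=0$ at both ends of the white diagonal, along which $H_Y$ decreases strictly. This proves the claim.

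Thus $f^*$ is subharmonic in $B(x,2r)$, with $f^*\le0$ and $f^*(y)<0$. But outer vertices accumulate at $x$, so $f^*(x)=0$. This contradicts the strong maximum principle.
\end{proof}

\subsection{One marked point}

Write $P_{\hat a}(z)=(1-|z|^2)/|z-\hat a|^2$.

\begin{proposition}\label{prop:poisson}
If $a$ tends to $\hat a$, then $N_a>0$ for small $\delta$, and $H_a/N_a^2\to P_{\hat a}$ uniformly on compact subsets of $\overline\D\setminus\{\hat a\}$.
\end{proposition}

\begin{proof}
The only non-negative harmonic function which vanishes on $\partial\D\setminus\{\hat a\}$ and equals $1$ at the origin is $P_{\hat a}$. Recall also that $H_a>0$ at the black endpoints of outer sides. By Lemma~\ref{lem:limits}, it therefore suffices to rule out a sequence of black vertices $v$, staying away from $\hat a$, with $H_a(v)>0$ and $H_a(o^\delta)/H_a(v)\to0$.

For such a sequence, put $f=(1-H_a/H_a(v))_+$. Then $f^*\le1$ is subharmonic and equals $1$ at the origin. So $f^*=1$ in $\D$, and this persists along every subsequence. Let $\Gamma$ be an ascending path from $v$ to $v_a$. It is a screen for $f$, so by Lemma~\ref{lem:screen} it does not accumulate at any point of $\D$.

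Hence $\Gamma$ tends to $\partial\D$. Along a subsequence it crosses a fixed angular sector $\Sigma$ from one radius to the other. Let $\eta$ be the midpoint of the arc of $\Sigma$. Keep $f$ on the component of $\Sigma\setminus\Gamma$ adjacent to the origin, and replace it by $0$ elsewhere. Near $\eta$, no vertex of this component has an outer side, since its leg would reach $\partial\D$ inside $\Sigma$ without meeting $\Gamma$. Lemma~\ref{lem:boundary} therefore applies to the new function. It shows that $f^*<1$ at points of $\D$ close to $\eta$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:connect}
Each neighborhood of $\hat a$ contains a point $y\in\D$ such that black vertices tending to $y$ are eventually joined to $v_a$ by paths of $\Omega^\delta$ inside this neighborhood.
\end{corollary}

\begin{proof}
Choose $y$ such that $P_{\hat a}(y)$ exceeds the supremum of $P_{\hat a}$ outside the neighborhood, and take ascending paths.
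\end{proof}

\subsection{Two marked points}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Put $m=\langle\sigma_a\sigma_c\rangle$, $k^\delta=m/(N_aN_c)$, $A=H_a/N_a^2$ and $C=H_c/N_c^2$. Consider the two spinors $X_a/N_a\pm X_c/N_c$, transported along the boundary starting from $a$. Recall that a full turn reverses the sign. By \eqref{eq:Xbdry}, one of them, say $X$, equals
\begin{equation}\label{eq:twobdry}
\frac{\langle\sigma_a\sigma_s\rangle}{N_a}-\frac{\langle\sigma_c\sigma_s\rangle}{N_c}\ \text{ on the arc }(ac),\qquad
\frac{\langle\sigma_a\sigma_s\rangle}{N_a}+\frac{\langle\sigma_c\sigma_s\rangle}{N_c}\ \text{ on the arc }(ca).
\end{equation}
Comparing the two copies of $a$, we see that $H=H_X$ can be normalized to have boundary values $4k^\delta$ on $(ac)$ and $0$ on $(ca)$. The other spinor gives a function $H'$ with these boundary values exchanged, and $H+H'=2A+2C+4k^\delta$.

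At $v_a$, at $v_c$ and at the outer vertices, both $H$ and $H'$ are at least $\max(A,C)$. By Proposition~\ref{prop:max} this holds everywhere. Hence
\begin{equation}\label{eq:sandwich}
|H-A-C|\le\min(A,C)+4k^\delta.
\end{equation}
Let $\omega$ be the harmonic measure of the arc $(\hat a\hat c)$. If $k^\delta\to\infty$ along a subsequence, then $H/k^\delta\to4\omega$ by \eqref{eq:sandwich} and Lemma~\ref{lem:limits}(i). This contradicts Lemma~\ref{lem:limits}(ii).

We may thus assume that $k^\delta\to k<\infty$ and $H\to h$. By \eqref{eq:sandwich}, the harmonic function $h-P_{\hat a}-P_{\hat c}$ is bounded, so it equals $4k\omega$. Put $t=\pi(1-\omega)$. From the elementary identity $\sqrt{P_{\hat a}P_{\hat c}}=2\sin t/|\hat a-\hat c|$ we obtain
\begin{equation}\label{eq:h}
h-4k=\big(\sqrt{P_{\hat a}}-\sqrt{P_{\hat c}}\big)^2+\frac{4\sin t}{|\hat a-\hat c|}-\frac{4kt}{\pi}.
\end{equation}

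Suppose that $k>\pi/|\hat a-\hat c|$. Near the midpoint of the arc $(\hat a\hat c)$, we have $t\to0$ and the square in \eqref{eq:h} is $o(t)$. So $h<4k$ there, which contradicts Lemma~\ref{lem:limits}(ii).

Suppose now that $k<\pi/|\hat a-\hat c|$. For small $t_0>0$, the level line $\{t=t_0\}$ joins $\hat a$ to $\hat c$. On it $h-4k$ is bounded below by a positive constant and tends to $+\infty$ at both ends. Follow a long compact part of this line by a path of $\Omega^\delta$, and extend it at each end by an ascending path. These two extensions stay where $H$ is large, so they end at $v_a$ and $v_c$ respectively. We get a path $\Gamma$ from $v_a$ to $v_c$ on which $H>4k^\delta$. The same inequality holds at the white vertices next to its middle part.

On the other hand, $m^2/N_c^2=C(v_a)\to0$ and $N_a\le1$. So the first expression in \eqref{eq:twobdry} is positive at $a$, and by symmetry it is negative at $c$. It does not vary across absent edges. Hence, in the tile of some edge of $\Omega$, the spinor $X$ is not zero and changes sign at an outer vertex of the arc $(ac)$. This gives a strictly descending step, which we continue by a descending path up to an outer vertex. Since $H<4k^\delta$ after the first step, the path ends on the arc $(ca)$.

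This path must cross $\Gamma$. It does so by a descending step from a white vertex $u$ with $H(u)\le4k^\delta$. The crossed edge is therefore not in the middle part of $\Gamma$, and it is an ascending step from some vertex $v$. By (S2), $H(u)=H(v)>4k^\delta$, a contradiction.
\end{proof}

\section{Convergence of the interface}\label{sec:sle}

We can now state and prove the precise form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:sle}
Suppose that the tilings approximate a maximal surface. Let $(\Omega^\delta,D^\delta)$ be admissible, with Dobrushin boundary conditions at outer sides $a,b$ which tend to distinct points $\hat a,\hat b$. Then $(\phi^\delta(\gamma_+),\phi^\delta(\gamma_-))$ converges in law to $(\gamma,\gamma)$, where $\gamma$ is a chordal $\SLE_3$ in $\D$ from $\hat a$ to $\hat b$. The topology is that of uniform convergence up to reparametrization.

If moreover the $\partial D^\delta$ are Jordan curves which converge uniformly to a Jordan curve $\partial D$, then the curves $\gamma_\pm$ themselves converge to $\SLE_3$ in $D$.
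\end{theorem}

\subsection{The martingales}

We explore one of the curves $\gamma_\pm$ starting from $a$. At the current vertex $v_n$, we examine the unexplored edges one after the other, turning in the direction prescribed by the choice of $\pm$, until we find a wall. We follow this wall, and stop just before its endpoint $v_{n+1}$. Let $Z_n$ denote partition functions in $\Omega$ deprived of the examined edges. Given the first $n$ steps, the remaining walls are distributed according to the terms of $Z_n(v_n,v_b)$.

Let $\psi^\delta:D^\delta\to\HH$ be the conformal map which sends the ends of the two legs to $0$ and $\infty$, with $|\psi^\delta(o)|=1$. Changing the ends of these legs by $o(1)$ in $\D$, we may assume that they meet $\partial\D$ orthogonally. Let $g_t$ and $W_t$ be the Loewner maps and the driving function of the image curve, and let $t_n$ be the time of step $n$.

Fix $T>0$ and stop at the first step $n_T$ for which $t_n+\max_{t\le t_n}|W_t|\ge T$. By \eqref{eq:beurling}, each step up to then changes $t$ and $W$ by $o(1)$, uniformly. For some $R=R(T)$, the image of the curve and of all edges at its vertices stays in $\{|z|<R/2\}$. Let $x\in\{-R,R\}$, and choose outer sides $c$ with $\psi^\delta(v_c)\to x$.

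\begin{proposition}\label{prop:martingale}
For small $\delta$, the ratio $\mu_n=Z_n(v_n,v_c)/Z_n(v_n,v_b)$ is a martingale up to time $n_T$. Uniformly over $n\le n_T$ and over all possible explorations,
\begin{equation}\label{eq:mart}
\frac{\mu_n}{\mu_0}=\frac{x\,g_{t_n}'(x)^{1/2}}{g_{t_n}(x)-W_{t_n}}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:connect}, the vertices $v_b$ and $v_c$ are joined by a path of $\Omega^\delta$ whose image lies in $\{|z|>3R/4\}$ and passes within $o(1)$ of $iR$. This path is never examined. So, for each conceivable next step, the two partition functions $Z_{n+1}(v_{n+1},v_b)$ and $Z_{n+1}(v_{n+1},v_c)$ are both zero or both positive. The step along an edge $e$ has probability $x_eZ_{n+1}(v_{n+1},v_b)/Z_n(v_n,v_b)$. The martingale property now follows from
\[
Z_n(v_n,v_c)=\sum_ex_eZ_{n+1}(v_{n+1},v_c).
\]

To prove \eqref{eq:mart}, choose one exploration and one $n\le n_T$ for each $\delta$. Move the base point to the limit of $(\psi^\delta)^{-1}(iR)$. Let $D'$ be $D^\delta$ minus the explored curve. Along a subsequence, $D'$ converges in the Carath\'eodory sense and $W_{t_n}$ converges. Let $\Omega'$ be the component of $v_b$ after removal of the examined edges. It contains $v_c$ and $v_n$.

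The explored curve avoids $\Omega'$ and meets every examined edge. So these edges lie in the outer face of $\Omega'$, which is therefore a discrete domain with $|\Omega'|\subset D'$. An outer side of $\Omega'$ either is outer for $\Omega$, or enters a face bordered by an examined edge. In both cases it has a short leg in $D'$. Thus $(\Omega',D')$ is admissible. Let $a'$ be an outer side of $\Omega'$ at $v_n$. Its limit is the image of the tip of the curve, by \eqref{eq:beurling}.

Use primes for the quantities attached to $\Omega'$. Let $\Phi$ be the limit of $\phi'\circ(\phi^\delta)^{-1}$, where $\phi'$ is the Riemann map of $D'$. It extends analytically near $\hat b$ and $\hat c$. We claim that
\begin{equation}\label{eq:local}
(N'_c/N_c)^2\longrightarrow|\Phi'(\hat c)|,
\end{equation}
and likewise at $b$. Indeed, the two graphs agree around the vertices of $|\Omega'|$ in a fixed neighborhood of $\hat c$. There $H'_c-H_c$ vanishes at $v_c$ and at the outer vertices. On the edge of the neighborhood it is $O(N_c^2+N_c'^2)$, by Proposition~\ref{prop:poisson}. By Proposition~\ref{prop:max}, the same bound holds inside. Hence every limit of
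\[
\frac{N_c'^2\,P_{\Phi(\hat c)}\circ\Phi-N_c^2\,P_{\hat c}}{N_c^2+N_c'^2}
\]
is bounded near $\hat c$. As $(P_{\Phi(\hat c)}\circ\Phi)/P_{\hat c}$ tends to $1/|\Phi'(\hat c)|$ at $\hat c$, this proves \eqref{eq:local}.

By \eqref{eq:HT}, \eqref{eq:local} and Theorem~\ref{thm:corr},
\[
\frac{\mu_n}{\mu_0}\longrightarrow
\left|\frac{\Phi'(\hat c)}{\Phi'(\hat b)}\right|^{1/2}
\frac{|\hat a'-\Phi(\hat b)|\;|\hat a-\hat c|}{|\hat a'-\Phi(\hat c)|\;|\hat a-\hat b|}.
\]
This expression is invariant under M\"obius changes of both coordinates. In the half-plane, where $\Phi$ becomes the limit of $g_{t_n}$, it reads \eqref{eq:mart}.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:sle}]
Fix a small $\rho>0$. Given $n<n_T$, continue the exploration until the first step at which $\Delta t\ge\rho^2$ or $|\Delta W|\ge\rho$. Put $y=g_{t_n}(x)-W_{t_n}$. It has the sign of $x$, and it is bounded away from $0$ and $\infty$ in terms of $T$. By Loewner's equation, the relative increment of $g_t'(x)^{1/2}/(g_t(x)-W_t)$ is
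\[
\frac{\Delta W}{y}+\frac{(\Delta W)^2-3\Delta t}{y^2}+O(\rho^3).
\]
By Proposition~\ref{prop:martingale}, applied with $T+1$, its conditional expectation is $O(\rho^3)$ once $\delta$ is small. Using both $x=R$ and $x=-R$, we get
\begin{equation}\label{eq:moments}
\mathbb E[\Delta W\mid\mathcal F_n]=O(\rho^3),\qquad
\mathbb E[(\Delta W)^2-3\Delta t\mid\mathcal F_n]=O(\rho^3),
\end{equation}
where $\mathcal F_n$ is generated by the first $n$ steps. By Proposition~\ref{prop:LSW}, $W$ converges in law to $\sqrt3B$, with $B$ a standard Brownian motion.

The reversed curve is explored from $b$ by the same rule, turning in the other direction, so its driving function converges as well. Theorem~\ref{thm:SS} gives the convergence of each of the curves $\phi^\delta(\gamma_\pm)$ to $\SLE_3$.

In any joint subsequential limit, one of these two simple curves is weakly to the left of the other. The areas on their left have the same law, so the curves coincide. The last assertion follows from Rad\'o's theorem.
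\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In each case Definition~\ref{def:approx} holds with $\vartheta=0$.

(i) A critical doubly periodic model has a doubly periodic $s$-embedding for which $Q$ is periodic \cite[Lemma 2.3]{Chelkak}. Any other periodic drawing differs from it by a linear map and a bounded displacement.

(ii) The tiles are kites, with the centers of the circles as black vertices. One can take $Q$ equal to the radius at black vertices and to $0$ at white ones.

(iii) Apply (ii) to the circumcircles, discarding the edges with $\alpha+\beta=\pi$, for which $J=0$. The half-angles of a tile are $\alpha,\beta$ at its black vertices and $(\pi-\alpha-\beta)/2$ at its white ones. The coupling of the white spins satisfies $e^{-2J}=x_e$, that is, $\sinh2J=\cot\theta_e$. Formula \eqref{eq:theta} gives the stated value.
\end{proof}

Our argument gives no rate of convergence and says nothing about the loops that accompany the interface. This leaves the following problem.

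\begin{question}
Under the sole assumption of Theorem~\ref{thm:main}, does the collection of all spin loops converge to $\mathrm{CLE}_3$?
\end{question}

\appendix

\section{Conformal maps and Loewner chains}\label{sec:app}

We gather here the results from the continuum used above. For the first two, see \cite{Lawler,Pommerenke}.

If $\phi:D\to\D$ is conformal with $\phi(o)=0$, Beurling's estimate implies that every connected set $E\subset D$ satisfies
\begin{equation}\label{eq:beurling}
\diam\phi(E)\le C\left(\frac{\diam E}{\dist(o,\partial D)}\right)^{1/2},
\end{equation}
with an absolute constant $C$. Rad\'o's theorem states that if Jordan curves $\partial D^\delta$ converge uniformly, as parametrized curves, to a Jordan curve $\partial D$, then the normalized maps $(\phi^\delta)^{-1}$ converge uniformly on $\overline\D$.

The next statement is the outcome of the Skorokhod embedding argument of Lawler, Schramm and Werner.

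\begin{proposition}[{\cite[Section 3.3]{LSW}}]\label{prop:LSW}
Consider random driving functions started at $0$ and revealed step by step, as in Section~\ref{sec:sle}. Suppose that, for every $T$, the variations of $t$ and $W$ during one step up to $n_T$ tend to $0$ uniformly. Suppose also that \eqref{eq:moments} holds for all $n<n_T$, all small $\rho$ and all $\delta<\delta_0(\rho,T)$, with constants depending only on $T$. Then $W$ converges in law to $\sqrt3B$, uniformly on bounded intervals.
\end{proposition}

\begin{theorem}[{\cite[Corollary 1.8]{SS}}]\label{thm:SS}
Let $\kappa\le4$, and consider random simple curves in $\HH$ between two fixed boundary points. Suppose that the driving functions of these curves and those of their reversals both converge in law to $\sqrt\kappa B$, uniformly on bounded intervals. Then, after mapping $\HH$ to $\D$, the curves converge in law to $\SLE_\kappa$, uniformly up to reparametrization.
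\end{theorem}

\end{document}
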